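# An Elementary Proof of Almost-Linear Time Maximum Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Wice showed that a 2-pseudo-circulation carrying a sixth of the maximum flow can be computed in deterministic $m^{1+o(1)}$ time. Their proof imports a dynamic min-ratio cut data structure built on expander hierarchies. We prove their theorem, with an exact circulation, using only textbook tools. We keep a family of walks that generates all flows cheaply and uses each edge few times. When some edges change, we cut the few walks through them into pieces and rerun a static construction on the pieces.

## 1. Introduction

Let $G$ be a directed graph with $m$ arcs. Its capacities $c_e$ are integral and polynomially bounded, except that the arc $e_0=(t,s)$ has infinite capacity. Let $F$ be the maximum $s$–$t$ flow value. A vector $0\le f\le c$ is a *$\beta$-pseudo-circulation* if $f(\partial^+S)\le\beta f(\partial^-S)$ for every vertex set $S$. Li and Wice [LW26, Theorem 1] compute a 2-pseudo-circulation with $f_{e_0}\ge F/6$ in deterministic $m^{1+o(1)}$ time. A circulation is a 1-pseudo-circulation, so the following implies their theorem.

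**Theorem 1.** *A circulation $0\le f\le c$ with $f_{e_0}\ge F/6$ can be computed deterministically in time $m\cdot2^{O(\log^{3/4}m\,\log\log m)}$.*

**Previous proofs.** Almost-linear time maximum flow is due to Chen et al. [C+22] and was made deterministic in [B+23]. There have been two main simplifications.

- Van den Brand et al. [B+24] use dynamic min-ratio cuts. Their structure needs expander decomposition, a dynamic capacitated expander hierarchy, a reduction from fully dynamic to decremental tree cut sparsifiers, and a mechanism for detecting changed edges. It gives minimum-cost flow in deterministic time $m\cdot2^{O(\log^{5/6}m\,\log\log m)}$. Li and Wice, building on [Li26], simplify the outer loop and import this whole structure.
- Kyng, Meierhans, Probst Gutenberg and Sulser [KMPS26] extract min-ratio cycles from a dynamic distance oracle, which is a hierarchy of dynamic vertex and edge sparsifiers.

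**What is new.** We remove this machinery. The only outside facts we use are Dijkstra's algorithm, linear-time strong components, and the decomposition of a flow into paths and cycles. The proof needs no expanders, low-stretch trees, dynamic sparsifiers or link-cut trees.

The new ingredients are an object we call a *frame*, a short argument that repairs it (Section 2), and its static construction (Section 3). The outer loop (Section 4) is a simplified form of the barrier method of [C+22], with the return arc counted many times like the anchors of [LW26].

**Other credits.** Cycle bases that use each edge few times appear in [FH21, Kna26] and are applied to edge failures in [LPS26]. We also need them to be cheap to expand in and fast to build. Contracting pieces of a tree to find cycles comes from [PY19, LSY19]. The nested rebuilding schedule is standard; see [NSW17, HLS24].

**Conventions.** We assume that $m$ exceeds a suitable constant, and set
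$$\lambda=\lceil20\log_2m\rceil,\qquad a=3\lambda,\qquad D=\lceil\sqrt\lambda\,\rceil,\qquad k=a^D=2^{O(\sqrt{\log m}\,\log\log m)}.$$
Then $k^D\ge m^3$ and $k\ge6\lambda$.

Graphs may have loops and parallel edges. They have at most $m^3$ vertices and edges, and edge lengths $\ell_e$ between $m^{-O(1)}$ and $m^{O(1)}$. Edges are oriented, but walks and distances ignore orientation.

- For a walk $W$, the vector $[W]\in\mathbb Z^E$ counts forward minus backward traversals. The length $\ell(W)$ counts every traversal.
- The *load* of a family of walks on an edge is the total number of traversals of that edge.
- The *cost* of a combination $\sum\alpha_W[W]$ is $\sum|\alpha_W|\ell(W)$.
- For $x\in\mathbb R^E$, put $\|x\|=\sum\ell_e|x_e|$. The *terminals* of $x$ are the vertices where it violates flow conservation.

## 2. Frames and their repair

**Definition.** A *$Q$-frame* is a family $\mathcal W$ of walks, together with a *label* $\Lambda(v)$ of at most $Q$ walks for each vertex $v$, such that:

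- **(F1)** $\mathcal W$ consists of all single edges and some *composite* walks. Each composite walk is stored as the concatenation of two members, its *halves*, each possibly reversed.
- **(F2)** $\mathcal W$ has load at most $Q$ on every edge.
- **(F3)** Every $x\in\mathbb R^E$ is a combination, of cost at most $Q\|x\|$, of members of $\mathcal W$ that are closed or lie in the label of a terminal of $x$.

Labels may also list walks outside $\mathcal W$, so we never need to remove anything from a label.

**Proposition 2.** *There is $q=k^{O(1)}$, $q\ge k$, such that a $q$-frame of any graph with $\mu\le m^2$ edges and no isolated vertices can be computed in time $O(\mu q)$.*

We prove this in Section 3. The next lemma shows that it also handles updates.

Suppose we have a $Q$-frame $(\mathcal W,\Lambda)$, and the edges in a set $X$ receive new lengths. Call a member *broken* if it traverses an edge of $X$. Form a graph $H$ whose edges are the following members, each viewed as one edge with the same ends and length:

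- the edges of $X$, with their new lengths;
- the unbroken halves of broken walks;
- the unbroken members in the labels of the ends of edges of $X$.

At most $Q|X|$ members are broken, so $H$ has at most $5Q|X|$ edges. Compute a $q$-frame $(\mathcal W_H,\Lambda_H)$ of $H$, and read its walks as walks in the original graph. Put
$$\mathcal W'=\{\text{unbroken members of }\mathcal W\}\cup\mathcal W_H,\qquad \Lambda'(v)=\Lambda(v)\cup\bigcup_z\Lambda_H(z).\tag{1}$$
Here $z$ ranges over $v$ and the ends of the walks in $\Lambda(v)$, and $\Lambda_H(z)=\emptyset$ for $z$ outside $H$.

**Lemma 3 (repair).** *$(\mathcal W',\Lambda')$ is a $4qQ$-frame for the new lengths.*

*Proof.* (F1) holds because halves of unbroken walks are unbroken. The edges of $H$ are distinct members of $\mathcal W$, so the load is at most $Q+qQ$. Labels have size at most $Q+(2Q+1)q\le4qQ$.

For (F3), take any $x$ and let $x_0$ be $x$ with its $X$-coordinates set to zero. The norm of $x_0$ is the same for the old and new lengths. Expand $x_0$ in the old frame, at cost at most $Q\|x_0\|$. Keep the terms whose walks are unbroken and are either closed or in the label of a terminal of $x$. Let $x_1$ be their sum.

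Every terminal of $x_0$ is a terminal of $x$ or an end of an edge of $X$. So the walk in each remaining term is broken or is an edge of $H$. Split broken walks into halves repeatedly until every piece is an edge of $H$. The pieces in $X$ cancel, because $x_0-x_1$ vanishes on $X$. Dropping them and adding $x-x_0$ expresses $x-x_1$ as a vector $y$ on the edges of $H$, with
$$\|y\|\le Q\|x_0\|+\|x-x_0\|\le Q\|x\|.$$

The terminals of $y$ are those of $x-x_1$. Each is a terminal of $x$ or an end of a walk in the label of one. So expanding $y$ in the frame of $H$ uses only walks allowed by (1). Together with the kept terms, the cost is at most $(Q+qQ)\|x\|$. ∎

## 3. Building a frame

We start with the classical neighborhood covers of [ABCP98], and include the proof.

**Lemma 4 (covers).** *Given $r>0$, one can find in near-linear time at most $\lambda$ rooted forests in the graph, of depth at most $\lambda r$, such that every ball of radius $r$ lies within the vertex set of one tree.*

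*Proof.* To build one forest, start with the whole graph and let $A$ be the set of vertices whose balls are not yet covered. While $A\ne\emptyset$, pick $v\in A$ and grow balls $B(\rho)$ around $v$ in the remaining graph. Stop at the first $\rho\in\{0,2r,4r,\dots\}$ for which $B(\rho+2r)$ has at most twice as many vertices of $A$ as $B(\rho)$, and at most twice its total degree. Each failure doubles one of these two quantities, so $\rho+r\le\lambda r$.

Add the shortest-path tree of $B(\rho+r)$ to the forest and delete its vertices from the graph. Remove $B(\rho+2r)$ from $A$. The $r$-balls of vertices still in $A$ remain intact. The vertices of $A\cap B(\rho)$ are now covered, and they are at least half of those removed from $A$. So each forest halves the number of uncovered balls. Dijkstra's work is charged to the degrees of the deleted vertices. ∎

A *chord* of a tree $T$ is an additional edge $e$ with both ends in $T$. Write $C_T(e)$ for the vector of its fundamental cycle. Fundamental cycles can put a large load on a tree edge. The next lemma replaces them by closed walks of small load, by routing chords through other chords and retiring overused tree edges.

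**Lemma 5 (spreading the load).** *Let $T$ be a tree and $N$ a set of at most $k^d$ chords, where $0\le d\le D$. In time $(|T|+|N|)k^{O(1)}$ one can list $|N|$ closed walks in $T+N$ such that:*

- *(a) each consists of at most $a^d$ chords, joined by possibly empty simple paths of $T$;*
- *(b) each $C_T(e)$, $e\in N$, is a sum of at most $a^d$ terms $\pm[W]$ with $W$ listed;*
- *(c) the load on every edge of $T+N$ is at most $a^dk^7$.*

*Proof.* We use induction on $d$. Put $\mu=|N|$. If $\mu\le1$, list the fundamental cycles. This covers $d=0$.

Otherwise, repeatedly remove leaves and suppress degree-two vertices that are not ends of chords. Then $T$ has fewer than $4\mu$ edges. We undo this in the output.

Root $T$, group its edges by depth modulo $k^3$, and *cut* the smallest group, which has at most $4\mu/k^3$ edges. The components formed by uncut edges are *blocks*. A simple path in a block has fewer than $2k^3$ edges.

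Split $N$ into at most $k$ batches of at most $k^{d-1}$ chords. Start with $N_0=\emptyset$ and process each batch in turn:

1. Form the graph whose vertices are the current blocks and whose edges are the batch. Apply Lemma 4 with unit lengths and $r=1$. Put the chords used by the forests into $N_0$. Assign every other chord of the batch to one cover tree containing both its ends.
2. Expand the blocks of each cover tree $Y$ to get a tree $T_Y$ in $T+N_0$. Recurse on $T_Y$ with its assigned chords, and list the resulting walks.
3. Cut every edge of $T$ whose load from the batches so far exceeds $k^7$.

Finally, recurse on the whole tree $T$ with chords $N_0$, and list those walks too. We check below that $|N_0|\le k^{d-1}$.

*Property (a).* A simple path of $T_Y$ consists of at most $2\lambda$ chords and $2\lambda+1$ simple paths in blocks. So a walk from step 2 has at most $(2\lambda+1)a^{d-1}\le a^d$ chords, joined by simple paths in blocks. Walks from the final call satisfy (a) by induction.

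*The size of $N_0$.* Step 2 lists at most $\mu$ walks in all. Since $a^d\le k$, each traverses edges of $T$ at most $2k^4$ times. Hence step 3 cuts at most $2\mu/k^3$ edges in all. There are thus always at most $1+6\mu/k^3$ blocks, so each forest has at most $6\mu/k^3$ edges. Therefore
$$|N_0|\le k\cdot\lambda\cdot6\mu/k^3\le\mu/k\le k^{d-1}.$$

*Property (b).* For $e\in N_0$, use the final call. If $e$ was assigned to $Y$, then $C_{T_Y}(e)$ equals $C_T(e)$ plus at most $2\lambda$ terms $\pm C_T(e')$ with $e'\in N_0$. Solving for $C_T(e)$ and applying induction gives at most $(2\lambda+1)a^{d-1}\le a^d$ terms.

*Property (c).* Let $B=a^{d-1}k^7$. One batch adds load at most $\lambda B$ to any edge, and the final call adds at most $B$. A chord takes part in only one batch. An edge of $T$ takes part in no further batch once its load exceeds $k^7$. So every load is at most $k^7+(\lambda+1)B\le aB$.

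*Time.* Apart from its subcalls, a call takes time $k^{O(1)}$ times its input size. The chord sets of its subcalls partition $N$, and their trees have total size $O(k\lambda\mu)$. So each of the at most $D$ lower levels of the recursion takes time $|N|k^{O(1)}$. ∎

**Proof of Proposition 2.** Apply Lemma 4 at every *scale* $r$, meaning every power of two between $m^{-\kappa}$ and $m^{\kappa}$, for a sufficiently large constant $\kappa$. Each vertex lies in $O(\lambda^2)$ trees.

*Labels.* Number the vertices of each tree $0,1,2,\dots$ in depth-first preorder. For $i>0$, let $2^j$ be the largest power of two dividing $i$, and call the tree path from $i$ to $i-2^j$ a *shortcut*. For fixed $j$ the intervals $[i-2^j,i]$ are disjoint, and the descendants of any vertex form an interval. So a tree edge lies on at most two of the tree's shortcuts for each $j$.

A vertex reaches the root by at most $\lambda$ shortcuts. Its label consists of these shortcuts, over all trees containing it. For connected $u\ne v$, some tree of scale less than $2\operatorname{dist}(u,v)$ contains both. Going through its root gives a $u$–$v$ walk $R_{uv}$ made of at most $2\lambda$ shortcuts from $\Lambda(u)\cup\Lambda(v)$, with
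$$\ell(R_{uv})\le8\lambda^2\operatorname{dist}(u,v).$$

*Closed walks.* A *link* is an edge or a shortcut. For each tree $T$ of scale $r$, regard the links of length at most $r$ with both ends in $T$ as chords. Apply Lemma 5 with $d=D$, and call the resulting closed walks *basic*. By (a), each has length at most $k(2\lambda+1)r$.

The links and basic walks have load $k^{O(1)}$, and we list them explicitly in time $\mu k^{O(1)}$. Halve each of them recursively down to single edges, and let $\mathcal W$ contain them and all their pieces. This multiplies the load by $O(\lambda)$ and gives (F1) and (F2).

*Property (F3).* We first show:

> $(*)$ A closed walk $K$ made of at most $6\lambda$ links is a combination of basic walks of cost $k^{O(1)}\ell(K)$.

Take the scale $r$ with $\ell(K)\le r<2\ell(K)$. The walk $K$ lies in a ball of radius $r$, so all its links are chords of one tree of that scale. Then $[K]$ is the signed sum of their fundamental cycles. By (b), it is a signed sum of at most $6\lambda k$ basic walks of that tree. This proves $(*)$.

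Next, let $P$ be a simple $u$–$v$ path with $u\ne v$. We claim that $[P]-[R_{uv}]$ is a combination of basic walks of cost $k^{O(1)}\ell(P)$. If $P$ is one edge, this is $(*)$. Otherwise split $P$ at a vertex $w$ into paths $P_1,P_2$ whose edge counts differ by at most one. Then
$$[P]-[R_{uv}]=\big([P_1]-[R_{uw}]\big)+\big([P_2]-[R_{wv}]\big)+\big([R_{uw}]+[R_{wv}]-[R_{uv}]\big).$$
The last term is a closed walk of at most $6\lambda$ links and length at most $16\lambda^2\ell(P)$, so $(*)$ applies. Recurse on the other two terms. There are at most $\lambda$ levels, and the subpaths at each level have total length at most $\ell(P)$. This proves the claim.

Finally, decompose $x$ into simple cycles and simple paths between terminals, at total cost $\|x\|$. Apply the claim to each path, noting that $R_{uv}$ uses only the labels of its ends. A loop is itself a closed member. Any other cycle is the difference of two simple paths with the same ends, so their terms $R_{uv}$ cancel. ∎

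## 4. Proof of Theorem 1

Set
$$L=\lceil\log^{1/4}m\rceil,\qquad Q=(4q)^{L+1},\qquad b=\lceil m^{2/L}\rceil,\qquad \varepsilon=\frac1{20Q}.$$
Both $Q$ and $b$ are $2^{O(\log^{3/4}m\,\log\log m)}$.

### 4.1 Improving a circulation

Discard loops, arcs of capacity zero, and everything outside the strong component of $s$. If $t$ is discarded, then $F=0$ and we return zero. Otherwise $F$ is unchanged. Multiply all capacities, and hence $F$, by a power of two in $[8m,16m)$. We undo this scaling at the end.

Fix an out-tree and an in-tree rooted at $s$. For every arc $(u,v)$, send two units from $s$ to $u$, across the arc, and back to $s$ along these trees. Subtree sums compute the resulting circulation $f^0$ in linear time. It satisfies $2\le f^0_e\le6m\le c_e-2$. We start from $f=f^0$.

Give each arc $e\ne e_0$ two *slacks*, $f_e$ and $c_e-f_e$. Give $e_0$ a total of $12m$ slacks, all equal to $f_{e_0}$. Writing $\sigma_j$ for the slacks, we will increase
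$$\Phi(f)=\sum_j\phi(\sigma_j),\qquad\text{where }\phi(\sigma)=\ln\sigma-\frac1\sigma,\quad\phi'(\sigma)=\frac1\sigma+\frac1{\sigma^2}.$$
Initially $\Phi\ge0$. While all slacks are positive, they are at most $C=\sum_{e\ne e_0}c_e$, so $\Phi\le14m\ln C-\sum_j1/\sigma_j$. Thus $\Phi=O(m\log m)$, and $\Phi\ge0$ keeps every slack between $1/(14m\ln C)$ and $C$.

Each arc keeps a *recorded* value $\bar f_e$, which is a current or past value of $f_e$. Let $\bar\sigma_j$ be the corresponding slacks. Let $w_j$ be $\phi'(\bar\sigma_j)$ rounded up, within a factor $1+\varepsilon$, to a binary number with $O(\log m)$ bits. Summing over the slacks of $e$, define
$$\ell_e=\sum_jw_j,\qquad g_e=\sum_j\pm w_j,$$
with a minus sign only for the slack $c_e-f_e$.

If $\ell_e|f_e-\bar f_e|\le2\varepsilon$, then each slack of $e$ has $|\sigma_j-\bar\sigma_j|\le2\varepsilon\bar\sigma_j$, because $\ell_e\ge1/\bar\sigma_j$. Since $\varepsilon\le1/20$, this gives
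$$\sigma_j>0\quad\text{and}\quad|\phi'(\sigma_j)-w_j|\le5\varepsilon w_j.\tag{2}$$

Call a closed walk $W$ *good* if $|g\cdot[W]|\ge7\varepsilon\,\ell(W)$. A *step* along $W$ adds $\pm\eta[W]$ to $f$. The sign is that of $g\cdot[W]$, and $\eta$ is the power of two with $\varepsilon/2<\eta\,\ell(W)\le\varepsilon$.

**Lemma 6.** *Suppose $\ell_e|f_e-\bar f_e|\le\varepsilon$ for all $e$.*

- *(a) A step along a good walk keeps all slacks positive and increases $\Phi$ by at least $\varepsilon^2$.*
- *(b) If $f_{e_0}<F/6$, then every $Q$-frame for $\ell$ contains a good walk.*

*Proof.* (a) The step changes $f_e$ by at most $\varepsilon/\ell_e$, so (2) holds throughout. The derivative of $\Phi$ in the direction $\pm[W]$ is therefore at least $(7\varepsilon-5\varepsilon)\ell(W)$. Multiply by $\eta$.

(b) Let $f^*$ be the average of $f^0$ and a maximum flow returned through $e_0$. Its slacks $\sigma_j^*$ are at least 1, and $f^*_{e_0}\ge F/2$. Put $x=f^*-f$ and $\tau_j=w_j(\sigma_j^*-\sigma_j)$. Then $g\cdot x=\sum\tau_j$ and $\|x\|=\sum|\tau_j|$.

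By (2), $w_j$ is within a factor 2 of $\phi'(\sigma_j)$. Each slack of $e_0$ has $\sigma_j^*\ge3\sigma_j$, so $\tau_j\ge1$. A negative $\tau_j$ satisfies
$$|\tau_j|\le2\phi'(\sigma_j)(\sigma_j-1)=2(1-\sigma_j^{-2})<2.$$
So the positive terms total at least $12m$, and the negative terms total at most $4m$ in absolute value. Hence $g\cdot x\ge\|x\|/2>0$.

The circulation $x$ has no terminals, so (F3) expands it in closed members. If none were good, we would have $g\cdot x\le7\varepsilon Q\|x\|<\|x\|/2$, a contradiction. ∎

### 4.2 The algorithm

We maintain a family of *live* walks, which always includes the single arcs. Each live walk stores its ends, $\ell(W)$, $g\cdot[W]$, and pointers to and from its halves. It also stores a *pending flow* $p_W$, initially zero. Starting with $\bar f=f^0$, we represent the circulation as
$$f=\bar f+\sum_{W\text{ live}}p_W[W].$$
A step changes just one number $p_W$. The following operations leave $f$ unchanged.

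- **Push** a composite walk $W$: add $p_W$ to the pending flows of its halves, negated for a reversed half, and set $p_W=0$.
- **Delete** a set of composite walks: push and discard them, handling each walk before its halves.
- **Refresh** an arc $e$: delete all live composite walks through $e$, found by following pointers up from $e$. Then move $p_e$ into $\bar f_e$, so that $\bar f_e=f_e$, and recompute $\ell_e$ and $g_e$.
- **Settle**: while some live $W$ has $\ell(W)|p_W|>\varepsilon/Q$, push it if it is composite and refresh it if it is an arc.

The stored values of a live walk stay correct, since a refresh deletes every composite walk it would affect. We keep a list of the good live walks and a list of those above the settling threshold.

The algorithm is the single call $\mathrm{Phase}(0)$.

> **Phase$(i)$**
>
> 1. If $i=0$, build a frame by Proposition 2. Otherwise apply Lemma 3 to the frame from line 1 of the parent call, with $X$ the set of arcs refreshed since then. The new walks become live.
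> 2. If $i<L$, call $\mathrm{Phase}(i+1)$ $b$ times. If $i=L$, take one step along a good live walk; if there is none, output $f$ and halt.
> 3. Delete the surviving composite walks created in line 1. Then settle.

**Correctness.** When a child call starts, all walks created by its earlier siblings and their descendants have been deleted. So the live walks are exactly the parent's frame minus its composite walks through $X$.

By induction, after line 1 of $\mathrm{Phase}(i)$ the live walks form a $(4q)^{i+1}$-frame for the current lengths. In particular their load never exceeds $Q$. Each graph $H$ therefore has at most $mQ\le m^2$ edges and polynomially bounded lengths, as Proposition 2 requires.

At line 2 of $\mathrm{Phase}(L)$, no pending flow has changed since the last settling, or since the start. So (F2) gives
$$\ell_e|f_e-\bar f_e|\le\sum_W\big|[W]_e\big|\,\ell(W)\,|p_W|\le Q\cdot\frac\varepsilon Q=\varepsilon,$$
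and Lemma 6 applies. By part (a), the number of steps is $J=O(mQ^2\log m)<m^2\le b^L$. Hence the algorithm halts in line 2 before $\mathrm{Phase}(0)$ ends. By part (b), the output has $f_{e_0}\ge F/6$.

**Time for settling.** Give single arcs height $h=1$, and give a composite walk height one more than its taller half. A chain of halves ending at an arc consists of walks through that arc, so $h\le Q$. Consider
$$\Psi=\sum_{W\text{ live}}h(W)\,\ell(W)\,|p_W|.$$
It starts at zero, and a step increases it by at most $Q\varepsilon$. Pushing $W$ decreases it by at least $\ell(W)|p_W|$, because the lengths of the halves sum to $\ell(W)$. Refreshing $e$ erases the term of $e$ and does not increase the sum of the other terms.

So every iteration of settling decreases $\Psi$ by more than $\varepsilon/Q$. There are thus at most $JQ^2$ iterations in all, each taking time $O(Q)$.

**Time for repairs.** Each refresh logs its arc and the at most $Q$ walks it deletes. A repair finds $X$ and the broken walks by reading the entries made since the parent's line 1, ignoring walks created after that line.

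Labels are evaluated only on demand, by unrolling (1) through the at most $L+1$ static label tables of the active calls. Discarded walks retain their ends for this purpose. One evaluation takes time $Q^{O(1)}$. By Proposition 2, a repair that reads $z$ entries thus takes time $(1+z)Q^{O(1)}$.

An entry is read only by children of the calls active when it was made, so at most $bL$ times. There are at most $JQ^2$ entries and $(L+1)(J+1)$ calls. Deletions in line 3 are charged to the creation of the deleted walks. So is the final computation of $f$, which deletes all composite walks.

All stored numbers are binary fractions with $O(\log m)$ bits, so the arithmetic is exact. The total time is
$$m\,b\,Q^{O(1)}=m\cdot2^{O(\log^{3/4}m\,\log\log m)}.\qquad\blacksquare$$

**Corollary 7.** *An exact maximum flow can be computed deterministically within the same time bound.*

*Proof.* Round the output one bit at a time, as in [Coh95]. Suppose all its values are multiples of $2^{-j}$, with $j\ge1$. The arcs carrying odd multiples form a subgraph with even degrees. Split it into cycles and send $2^{-j}$ around each, in the forward direction on $e_0$ if the cycle contains it. This preserves feasibility and removes one fractional bit.

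After $O(\log m)$ rounds we have an integral flow of value at least $F/6$. Repeating on the residual graph $O(\log m)$ times gives a maximum flow. ∎
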